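\documentclass[a4paper]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{{\bf Remark}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{On the existence of entropy solutions for multiphase
Buckley--Leverett flow with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove existence of global entropy solutions of the one-dimensional
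Buckley--Leverett system with quadratic (Corey) relative permeabilities. The
number of phases and their viscosities are arbitrary, and the initial and
injection data are only measurable. With three phases this is the standard
model for the flow of water, oil and gas in a porous medium. It has an umbilic
point, and its characteristic fields are not genuinely nonlinear. The solutions
are strong limits of the vanishing viscosity approximation. We associate with
every state a conformal map of the half-plane onto a comb domain, and this map
produces an explicit family of convex entropies indexed by a complex number.
Tartar's equation and the reflection principle then show that every Young
measure is a Dirac mass. As further consequences, the set of entropy solutions
is compact and periodic solutions converge to their mean.

\bigbreak\noindent
Keywords: hyperbolic conservation laws, three-phase flow, Corey model, umbilic
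point, vanishing viscosity, compensated compactness, conformal maps.\\
Mathematics Subject Classification numbers: 35L65, 35L80, 76S05, 30C20
\end{abstract}

\section{Introduction}
\label{sec:intro}

The displacement of one fluid by another in a one-dimensional porous medium is
governed by a scalar conservation law \cite{BL}, which is well posed for
bounded data \cite{Kr}. With three or more fluids one obtains a system that is
neither strictly hyperbolic nor genuinely nonlinear. Its Riemann problem has
been studied since the 1980s \cite{SS,IMPT,ASFMP}. To our knowledge, the
existence of solutions for general data has remained open, even for the basic
model with three phases and quadratic permeabilities.

We solve this problem for quadratic permeabilities and any number $N\ge2$ of
phases. The system is
\begin{equation}\label{eq:system}
s_t+f(s)_x=0,\qquad
f_i(s)=\frac{s_i^2/\mu_i}{\sum_{j=1}^N s_j^2/\mu_j},\qquad
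(t,x)\in(0,\infty)\times I,
\end{equation}
where $\mu_1,\dots,\mu_N>0$ are the viscosities of the fluids. The vector of
saturations $s$ takes values in the simplex
\[
\Delta=\Big\{s\in\R^N:\ s_i\ge0,\ \sum_i s_i=1\Big\}.
\]
We treat the Cauchy problem, where $I=\R$, and the injection problem, where
$I=(0,\infty)$. The data are
\begin{equation}\label{eq:data}
s(0,x)=s_0(x),\qquad f(s(t,0))=g(t),
\end{equation}
with $s_0$ and $g$ arbitrary measurable functions with values in $\Delta$. Here
and below, all conditions and terms at $x=0$ are omitted when $I=\R$.

A weak solution is a measurable function $s:(0,\infty)\times I\to\Delta$ such
that
\begin{equation}\label{eq:weak}
\int_0^\infty\!\!\int_I\big(s\varphi_t+f(s)\varphi_x\big)\,dx\,dt
+\int_I s_0(x)\varphi(0,x)\,dx+\int_0^\infty g(t)\varphi(t,0)\,dt=0
\end{equation}
for all $\varphi\in C_c^\infty(\R^2)$. We construct weak solutions that satisfy
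the entropy inequality for every convex entropy. They are limits, almost
everywhere, of solutions of the viscous problem
\begin{equation}\label{eq:viscous}
s^\eps_t+f(s^\eps)_x=\eps s^\eps_{xx},\qquad s^\eps(0,x)=s_0(x),\qquad
\big(f(s^\eps)-\eps s^\eps_x\big)(t,0)=g(t).
\end{equation}
As in \cite{MO}, the viscous boundary condition is chosen so that it passes to
the limit through the weak formulation.

The difficulty is the compactness of $\{s^\eps\}$. The theorems of Glimm
\cite{Gl} and of Bianchini and Bressan \cite{BB} need data of small variation
near a strictly hyperbolic state. For large data the usual tool is the
compensated compactness of Tartar and Murat \cite{Ta,Mu}. DiPerna \cite{DiP} and
Serre \cite{Se86} developed it for strictly hyperbolic pairs of equations, and
Chen and Kan \cite{CK} for pairs with an isolated umbilic point and a quadratic
flux. Beyond two equations it has been applied to systems with a special
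structure, such as those of chromatography \cite{JPP} and strictly hyperbolic
rich systems \cite{Se00}. These results do not cover \eqref{eq:system}, which has
umbilic points in the interior and at the vertices of $\Delta$, and loses genuine
nonlinearity as well.

Our proof uses the function
\begin{equation}\label{eq:Fintro}
F_s(p)=\frac1p+\sum_{i=1}^N\mu_i\log\Big(1-\frac{s_i}{\mu_i\,p}\Big).
\end{equation}
It maps the upper half-plane conformally onto a \emph{comb}, that is, a
half-plane with finitely many horizontal slits. We show that for fixed $\lambda$
the inverse $p=F_s^{-1}(\lambda)$ is a complex entropy. The imaginary part of its
primitive in $\lambda$ is a convex entropy, Lipschitz continuous on all of
$\Delta$. Because of this convexity, no estimate of second derivatives near the
umbilic points is needed. Suppose now that the length of a slit varies on the
support of a Young measure. Then Tartar's equation produces a bounded holomorphic
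function which is real on both sides of a half-strip, and which therefore
converges exponentially fast at infinity. The term $1/p$ in \eqref{eq:Fintro}
forces the same function to decay like $1/\lambda$. This contradiction takes the
place of genuine nonlinearity.

Generating functions of logarithmic (``waterbag'') type, and their relation to
slit maps, are known in the theory of the Benney equations and of integrable
systems of hydrodynamic type; see Gibbons and Tsarev \cite{GT} and Pavlov
\cite{Pa}, and also \cite{BM}. The study of the ratio between the mean flux and
the mean density of an entropy with one-sided support goes back to Serre
\cite{Se86}; see also \cite{LPT}.

\subsection{Physical motivations}
\label{sec:physical}

Consider $N$ immiscible incompressible fluids that fill a horizontal homogeneous
porous medium. After rescaling, conservation of mass and Darcy's law read
\[
\partial_ts_i+\partial_xV_i=0,\qquad
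V_i=-\frac{k_i}{\mu_i}\,\partial_xP_i,\qquad \sum_iV_i=1,
\]
where $P_i$ is the pressure of the phase $i$ and $k_i$ is its relative
permeability. The quadratic Corey model is the choice $k_i=s_i^2$. If
capillarity is neglected, all the pressures are equal and $V_i=f_i(s)$. For
$N=3$ this is the model used to describe oil recovery by alternating injection of
water and gas \cite{MP}. The injection data then change in time, so that waves of
large amplitude interact.

If instead $P_i=P-\eps\mu_i/s_i$, then $V_i=f_i(s)-\eps\,\partial_xs_i$, which
gives \eqref{eq:viscous}. Thus $\eps\to0$ is the limit of vanishing capillarity
for this law of capillary pressure. Three-phase flow with fixed capillarity is
studied in \cite{FS}.

\begin{rem}
Near an umbilic point the admissible shocks depend on the diffusion matrix
\cite{IMP}, and we only consider the identity matrix. The proof uses the
quadratic form of the permeabilities and the absence of gravity. We do not prove
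uniqueness.
\end{rem}

\section{Hyperbolic system and the existence of entropy solutions}
\label{sec:definition}

Let $\Delta^\circ$ be the set of $s\in\Delta$ with all $s_i>0$. We write
\begin{equation}\label{eq:u}
u_i=\frac{s_i}{\mu_i},\qquad M=\sum_i\mu_iu_i^2,\qquad\text{so that}\qquad
f_i=\frac{\mu_iu_i^2}{M},\qquad \sum_i\mu_iu_i=1 .
\end{equation}
On the hyperplane $\{\sum_i s_i=1\}$ we have $M\ge1/\sum_i\mu_i$, and $f$ is
smooth and bounded there, with bounded derivatives. We denote by
$s^*\in\Delta^\circ$ the state at which all the $u_i$ are equal.

\begin{rem}
When the $u_i$ are positive and distinct, the characteristic speeds are the
numbers $2p/M$, where $p$ runs over the $N-1$ zeros of
$\sum_i\mu_iu_i^2/(p-u_i)$. All the speeds equal $2$ at $s^*$, and all of them
vanish at the vertices of $\Delta$. On each segment joining a vertex to the
opposite face through $s^*$, the system reduces to a scalar law whose flux has an
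inflection point.
\end{rem}

\begin{defn}
A \emph{convex pair} is a pair $(\eta,q)$ of real functions, continuous on
$\Delta$ and $C^1$ on $\Delta^\circ$, such that $\eta$ is convex and
$dq=d\eta\circ Df$ on $\Delta^\circ$. We call it a \emph{Lipschitz convex pair} if
$\eta$ and $q$ are Lipschitz continuous. An \emph{entropy solution} is a weak
solution such that
\begin{equation}\label{eq:entropy}
\int_0^\infty\!\!\int_I\big(\eta(s)\varphi_t+q(s)\varphi_x\big)\,dx\,dt
+\int_I\eta(s_0)\varphi(0,x)\,dx\ge0
\end{equation}
for every convex pair and every nonnegative
$\varphi\in C_c^\infty([0,\infty)\times I)$.
\end{defn}

An example of a convex pair is
\begin{equation}\label{eq:boltzmann}
\eta_*=\sum_is_i\log u_i,\qquad q_*=\sum_if_i\log u_i-\frac12\log M .
\end{equation}
Indeed $\sum_i ds_i=0$ and $\sum_if_i\,du_i/u_i=dM/(2M)$, so that
$d\eta_*=\sum_i\log u_i\,ds_i$ and $dq_*=\sum_i\log u_i\,df_i$. The Hessian of
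$\eta_*$ is $\sum_i ds_i^2/s_i\ge|ds|^2$.

\begin{theorem}\label{th:main}
Let $N\ge2$ and $\mu_1,\dots,\mu_N>0$. Let $I=\R$ or $I=(0,\infty)$, and let
$s_0$ and $g$ be measurable with values in $\Delta$. Then every sequence
$\eps\to0$ has a subsequence along which the solutions $s^\eps$ of
\eqref{eq:viscous} converge almost everywhere in $(0,\infty)\times I$. The limit
is an entropy solution of \eqref{eq:system}, \eqref{eq:data}.
\end{theorem}

We deduce it from a local statement, which does not depend on the choice of the
approximation.

\begin{theorem}\label{th:compact}
Let $O\subset\R^2$ be open and let $s^n:O\to\Delta$ be measurable. Assume that
$\{\eta(s^n)_t+q(s^n)_x\}_n$ is precompact in $H^{-1}_\loc(O)$ for every
Lipschitz convex pair. Then a subsequence of $s^n$ converges almost everywhere.
\end{theorem}

\section{Viscous approximation and entropy estimates}
\label{sec:viscous}

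Let $0<\eps\le1$. Let $\Gamma(t,x,x')$ be the Green function of
$\partial_t-\eps\partial_{xx}$ on $I$, with the Neumann condition if
$I=(0,\infty)$. We understand \eqref{eq:viscous} in the integral form
\begin{equation}\label{eq:mild}
\begin{split}
s^\eps(t,x)={}&\int_I\Gamma(t,x,x')s_0(x')\,dx'
+\int_0^t\Gamma(t-t',x,0)g(t')\,dt'\\
&+\int_0^t\!\!\int_I\partial_{x'}\Gamma(t-t',x,x')f(s^\eps(t',x'))\,dx'\,dt' .
\end{split}
\end{equation}
Both $\Gamma(t,x,0)$ and $\int_I|\partial_{x'}\Gamma|\,dx'$ are bounded by
$C(\eps t)^{-1/2}$. Since $\sum_if_i=\sum_ig_i=1$, the right-hand side takes
values in the hyperplane $\{\sum_is_i=1\}$, on which $f$ is globally Lipschitz.
The contraction principle gives a unique global solution, bounded on bounded time
intervals, where it depends continuously on the data in the supremum norm. It is
smooth in $(0,\infty)\times I$ by interior parabolic regularity, and
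$s^\eps(t)\to s_0$ in $L^1_\loc$ as $t\to0$.

\begin{prop}[Entropy estimate]\label{prop:viscous}
The function $s^\eps$ takes values in $\Delta$. For every convex pair and every
nonnegative $\varphi\in C_c^\infty([0,\infty)\times I)$,
\begin{equation}\label{eq:ventropy}
\int_0^\infty\!\!\int_I\big(\eta(s^\eps)(\varphi_t+\eps\varphi_{xx})
+q(s^\eps)\varphi_x\big)\,dx\,dt+\int_I\eta(s_0)\varphi(0,x)\,dx\ge0 .
\end{equation}
For every compact $\omega\subset(0,\infty)\times I$ there is $C_\omega$,
independent of $\eps$ and of the data, such that
\begin{equation}\label{eq:dissipation}
\eps\iint_\omega|s^\eps_x|^2\,dx\,dt\le C_\omega .
\end{equation}
\end{prop}

\begin{proof}
We drop the index $\eps$. Fix $i$ and put $b=u_i/M$, which is a bounded function
of $(t,x)$. Then $z=s_i$ is the unique solution of the linear integral equation
obtained from \eqref{eq:mild} by writing $bz$ in place of $f_i(s)$.

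Consider this linear equation with a smooth coefficient $b$ and smooth
nonnegative data, all compactly supported in the interior of their domains. Its
solution satisfies $z_t+(bz)_x=\eps z_{xx}$ and $-\eps z_x(t,0)=g_i(t)$
classically, so it is nonnegative by the maximum principle. General bounded $b$
and nonnegative bounded data are bounded a.e.\ limits of such functions. Each term
of the Picard series passes to the limit, and the series converges uniformly along
the approximation. Hence $s_i\ge0$, and $s\in\Delta$.

Suppose first that $s_0$ takes values in $\Delta^\circ$. By the strong maximum
principle so does $s$. For a convex pair we then have
$\eta(s)_t+q(s)_x=\eps\,d\eta(s)\,s_{xx}$. Convexity gives
\[
\eta(s(x+l))+\eta(s(x-l))-2\eta(s(x))\ge
d\eta(s(x))\big(s(x+l)+s(x-l)-2s(x)\big),
\]
so $d\eta(s)\,s_{xx}\le\eta(s)_{xx}$ in the sense of distributions. This proves
\eqref{eq:ventropy}. For the pair \eqref{eq:boltzmann} we have
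\[
\eta_*(s)_t+q_*(s)_x-\eps\,\eta_*(s)_{xx}
=-\eps\sum_i\frac{(\partial_xs_i)^2}{s_i}\le-\eps|s_x|^2 .
\]
As $\eta_*$ and $q_*$ are bounded, testing with a cut-off function gives
\eqref{eq:dissipation}.

In general we replace $s_0$ by $(1-\delta)s_0+\delta s^*$ and let $\delta\to0$.
The solutions converge uniformly on bounded time intervals, and both inequalities
are preserved.
\end{proof}

We recall Murat's lemma \cite{Mu81,Da}. If a sequence is bounded in
$W^{-1,\infty}_\loc$, and is the sum of a precompact sequence in $H^{-1}_\loc$ and
of a locally bounded sequence of measures, then it is precompact in $H^{-1}_\loc$.

\begin{cor}\label{cor:murat}
For every Lipschitz convex pair and every sequence $\eps\to0$, the distributions
$\eta(s^\eps)_t+q(s^\eps)_x$ are precompact in
$H^{-1}_\loc((0,\infty)\times I)$.
\end{cor}

\begin{proof}
By \eqref{eq:ventropy} they are of the form $\eps\,\eta(s^\eps)_{xx}-m^\eps$ with
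$m^\eps\ge0$. The $m^\eps$ are bounded as distributions, hence locally bounded as
measures. Since $\eta$ is Lipschitz, \eqref{eq:dissipation} gives
$\eps\,\eta(s^\eps)_x\to0$ in $L^2_\loc$. Murat's lemma applies.
\end{proof}

\section{Comb domains and convex entropies}
\label{sec:comb}

\subsection{The conformal map}

Let $\C_+$ and $\C_-$ be the open upper and lower half-planes. For $s\in\Delta$
and $p\in\C_+$ define, with the principal branch of the logarithm,
\begin{equation}\label{eq:F}
F_s(p)=\sum_i\mu_i\Big[\log\Big(1-\frac{u_i}p\Big)+\frac{u_i}p\Big].
\end{equation}
By \eqref{eq:u} this is the function \eqref{eq:Fintro}. It extends continuously
to $\overline{\C_+}\setminus\{0,u_1,\dots,u_N\}$, with arguments in $[0,\pi]$,
and
\begin{equation}\label{eq:Fprime}
F_s'(p)=\frac1{p^2}\sum_i\frac{\mu_iu_i^2}{p-u_i}
=-\frac1{p^2}+\sum_i\mu_i\Big(\frac1{p-u_i}-\frac1p\Big).
\end{equation}
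Let $v_1>\dots>v_k$ be the distinct positive values among the $u_i$. Set
\begin{equation}\label{eq:heights}
S_j(s)=\{i:u_i\ge v_j\},\qquad h_j=\pi\sum_{i\in S_j(s)}\mu_i,\qquad H(s)=h_k .
\end{equation}

\begin{lem}\label{lem:comb}
For $j<k$, on the interval $(v_{j+1},v_j)$ we have $\im F_s=h_j$, while $\re F_s$
increases from $-\infty$ to a maximum $r_j$ and then decreases to $-\infty$. The
maximum is nondegenerate and is the only critical point. On $(0,v_k)$ we have
$\im F_s=H(s)$ and $F_s'<0$, and $\re F_s$ decreases from $+\infty$ to $-\infty$.
The function $F_s$ maps $\C_+$ conformally onto the comb
\[
\Omega_s=\{\im\lambda<H(s)\}\setminus
\Big((-\infty,0]\cup\bigcup_{j<k}\big((-\infty,r_j]+\ii h_j\big)\Big).
\]
\end{lem}

\begin{proof}
Put $y=1/p\in\C_-$ and $\Phi_s(y)=F_s(1/y)=y+\sum_i\mu_i\log(1-u_iy)$. Then
\begin{equation}\label{eq:Phi}
\Phi_s'(y)=1+\sum_{u_i>0}\frac{\mu_i}{y-1/u_i}
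=-y\sum_i\frac{\mu_iu_i^2}{1-u_iy},\qquad
0<\im\Phi_s(y)-\im y<H(s).
\end{equation}
On the real axis $\Phi_s''<0$ away from the points $1/v_j$. The real part of
$\Phi_s$ tends to $-\infty$ at these points and as $y\to-\infty$, and it tends to
$+\infty$ as $y\to+\infty$. This gives the stated boundary behaviour. On the
remaining interval $(-\infty,1/v_1)$ the function $\Phi_s$ is real, with maximum
$\Phi_s(0)=0$.

By \eqref{eq:Phi}, $\im\Phi_s'>0$ on $\C_-$. A difference quotient of $\Phi_s$ is
an average of $\Phi_s'$ along a segment, so it does not vanish. Hence $\Phi_s$ is
injective. It also extends continuously to the closure of $\C_-$ in the Riemann
sphere, with the value $\infty$ at $\infty$ and at the points $1/v_j$. The
boundary of $\Phi_s(\C_-)$ in $\C$ is therefore the image of the other real
points, which is $\partial\Omega_s$. So $\Phi_s(\C_-)$ is a component of
$\C\setminus\partial\Omega_s$, and it is $\Omega_s$ because $\im\Phi_s<H(s)$.
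\end{proof}

We call \emph{heights} the finitely many numbers $\pi\sum_{i\in S}\mu_i$, where
$S\subset\{1,\dots,N\}$. Let $\bar H$ be the largest one, and put
\[
B=\{0<\im\lambda<\bar H\},\qquad L=\{\lambda:\ \im\lambda\text{ is a height}\}.
\]
The boundary of every comb is contained in $L$. We define
\[
p(\lambda,s)=F_s^{-1}(\lambda)\quad\text{if }\lambda\in\Omega_s,\qquad
p(\lambda,s)=0\quad\text{if }\im\lambda>H(s).
\]
Since $|\log(1-z)+z|\le|z|^2$ for $|z|\le1/2$, we have $|F_s(p)|\le M/|p|^2$
whenever $|p|\ge2v_1$. Therefore
\begin{equation}\label{eq:pbound}
|p(\lambda,s)|\le C\big(1+|\lambda|^{-1/2}\big),
\end{equation}
with $C$ depending only on the viscosities.

Fix a height $h>0$. By Lemma \ref{lem:comb}, $p(\cdot,s)$ extends continuously to
the line $\im\lambda=h$ from above and from below. We denote the two boundary
values at $a+\ii h$ by $p_h^+(a,s)$ and $p_h^-(a,s)$. Define
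\[
r_h(s)=\begin{cases}
r_j&\text{if }h=h_j\text{ for some }j<k,\\
+\infty&\text{if }h\ge H(s),\\
-\infty&\text{otherwise.}
\end{cases}
\]
Lemma \ref{lem:comb} gives the following description of the boundary values.
\begin{itemize}
\item[(p-i)] If $a>r_h$, then $p_h^+=p_h^-\in\C_+$. If $a=r_h$, then
$p_h^+=p_h^-$ is real.
\item[(p-ii)] If $a<r_h$ and $h=h_j<H(s)$, then $p_h^+<p_h^-$ are the two roots
of $\re F_s=a$ in $(v_{j+1},v_j)$. The smaller root belongs to the upper side of
the slit because $F_s'>0$ there.
\item[(p-iii)] If $h=H(s)$, then $p_h^+=0$, and $p_h^-$ is the root of
$\re F_s=a$ in $(0,v_k)$.
\item[(p-iv)] If $h>H(s)$, then $p_h^+=p_h^-=0$.
\end{itemize}
In case (p-iii) the root satisfies
$a=1/p+\sum_{u_i>0}\mu_i\log(u_i/p-1)\le2/p$. Hence
\begin{equation}\label{eq:wall}
0<a\,p^-_{H(s)}(a,s)\le2\quad\text{for }a>0,\qquad
\lim_{a\to+\infty}a\,p^-_{H(s)}(a,s)=1 .
\end{equation}

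\begin{lem}\label{lem:continuity}
If $\lambda\in B\setminus L$, then $p(\lambda,\cdot)$ is continuous on $\Delta$.
\end{lem}

\begin{proof}
Let $s^n\to s$ and $p_n=p(\lambda,s^n)$. We have $F_{s^n}\to F_s$ locally
uniformly in $\C_+$. If $\lambda\in\Omega_s$, Hurwitz's theorem gives
$p_n\to p(\lambda,s)$.

Otherwise $\im\lambda>H(s)$, and we must show that the bounded sequence $p_n$ has
no limit point $p_\infty\ne0$. Along a subsequence converging to such a point we
would have $F_{s^n}(p_n)=\lambda$. If $p_\infty\in\C_+$, this gives
$\lambda\in\Omega_s$. If $p_\infty$ is one of the $u_i$, then
$\re F_{s^n}(p_n)\to-\infty$. If $p_\infty$ is any other real number, then
$\im F_{s^n}(p_n)$ converges to a height. All three cases are impossible.
\end{proof}

\subsection{The entropies}

Let $\lambda\in B$ and $s\in\Delta^\circ$, so that $H(s)=\bar H$. Take a solution
$p\in\overline{\C_+}$ of $F_s(p)=\lambda$ and set
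\begin{equation}\label{eq:pair}
\theta_i=\arg(p-u_i)\in[0,\pi],\qquad
\eta_\lambda(s)=\sum_is_i\theta_i-\arg p,\qquad
q_\lambda(s)=\sum_if_i\theta_i .
\end{equation}
The solution is unique unless $\lambda$ lies on a slit. In that case all the
solutions lie in one interval $(v_{j+1},v_j)$, so they give the same angles.

\begin{prop}\label{prop:convex}
For every $\lambda\in B$, the pair $(\eta_\lambda,q_\lambda)$ extends to a
Lipschitz convex pair on $\Delta$, and
\begin{equation}\label{eq:gradient}
d\eta_\lambda=\sum_i\theta_i\,ds_i,\qquad dq_\lambda=\sum_i\theta_i\,df_i
\qquad\text{on }\Delta^\circ .
\end{equation}
If $\lambda,\lambda'\in B$ and the segment $(\lambda,\lambda']$ does not meet
$L$, then for all $s\in\Delta$
\begin{equation}\label{eq:increment}
\eta_{\lambda'}-\eta_\lambda=\im\int_\lambda^{\lambda'}p(\zeta,s)\,d\zeta,\qquad
q_{\lambda'}-q_\lambda=\im\int_\lambda^{\lambda'}\frac{p(\zeta,s)^2}{M}\,d\zeta .
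\end{equation}
\end{prop}

\begin{proof}
\emph{Continuity.} Let $(\lambda_n,s^n)\to(\lambda,s)$ in $B\times\Delta^\circ$,
and let $F_{s^n}(p_n)=\lambda_n$. The $p_n$ are bounded by \eqref{eq:pbound}. They
cannot accumulate at one of the $u_i$, where $\re F_{s^n}(p_n)\to-\infty$. They
cannot accumulate at $0$ either: the $u_i^n$ are bounded below, so that
$|F_{s^n}(p)|\ge|p|^{-1}-C|\log|p||$ for small $p$. Every limit point therefore
solves $F_s(p)=\lambda$. This has two consequences. The functions in
\eqref{eq:pair} are continuous on $B\times\Delta^\circ$, and
\begin{equation}\label{eq:open}
\{(\lambda,s)\in B\times\Delta^\circ:\ \lambda\in\Omega_s\}\quad\text{is open,}
\end{equation}
since limits of real solutions are real.

\emph{Entropy relation.} Let $\lambda\in B\setminus L$. Then $p=p(\lambda,s)$ is a
smooth function of $s\in\Delta^\circ$, by the implicit function theorem. We have
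$\eta_\lambda=\im E$ and $q_\lambda=\im J$, where
\begin{equation}\label{eq:EJ}
E=\sum_is_i\log\Big(1-\frac{u_i}p\Big),\qquad
J=\sum_if_i\log(p-u_i)-\frac12\log M .
\end{equation}
Move $s$ at constant velocity $\dot s$, where $\sum_i\dot s_i=0$, and keep
$\lambda$ fixed. Let $z_i=u_i/p$, and let $\ell_i$ be the derivative of
$\log(1-z_i)$, so that $\dot z_i=-(1-z_i)\ell_i$. Differentiating
$F_s(p)=\lambda$ in the form \eqref{eq:F} gives $\sum_i\mu_iz_i\ell_i=0$. We
multiply this by $p$, and we also differentiate $u_i=pz_i$. The result is
\begin{equation}\label{eq:two}
\sum_is_i\ell_i=0,\qquad \dot u_i=u_i\,\frac{\dot p}p-(p-u_i)\ell_i .
\end{equation}
The first identity yields
\begin{equation}\label{eq:Edot}
\dot E=\sum_i\dot s_i\log(1-z_i)=\sum_i\dot s_i\log(p-u_i).
\end{equation}
The two identities together yield
\[
\frac{\dot M}{2M}=\frac1M\sum_is_i\dot u_i=\frac{\dot p}p+\sum_if_i\ell_i .
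\]
The derivative of $\log(p-u_i)$ is $\ell_i+\dot p/p$, and $\sum_if_i=1$. Hence
$\dot J=\sum_i\dot f_i\log(p-u_i)$. Taking imaginary parts we obtain
\eqref{eq:gradient}.

\emph{Convexity.} We differentiate \eqref{eq:Edot} once more. Since $\dot u_i$ is
real, we may replace it by its complex conjugate before using \eqref{eq:two}:
\[
\ddot E=\sum_i\mu_i\dot u_i\,\ell_i=\sum_i\mu_i\overline{\dot u_i}\,\ell_i
=-\sum_i\mu_i(\bar p-u_i)|\ell_i|^2 .
\]
Therefore
\begin{equation}\label{eq:hessian}
\ddot\eta_\lambda=(\im p)\sum_i\mu_i|\ell_i|^2\ge0 .
\end{equation}
By the continuity proved above, convexity and \eqref{eq:gradient} extend to
$\lambda\in B\cap L$. Since $0\le\theta_i\le\pi$, both $\eta_\lambda$ and
$q_\lambda$ are Lipschitz, uniformly in $\lambda$, and extend to $\Delta$.

\emph{Dependence on $\lambda$.} For fixed $s\in\Delta^\circ$, formulas
\eqref{eq:Fprime} and \eqref{eq:EJ} give $\partial_pE=pF_s'(p)$ and
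$\partial_pJ=p^2F_s'(p)/M$. So $E$ and $J$ are holomorphic functions of
$\lambda\in\Omega_s$, with derivatives $p$ and $p^2/M$. This proves
\eqref{eq:increment} on $\Delta^\circ$. It extends to $\Delta$ by Lemma
\ref{lem:continuity}, \eqref{eq:pbound} and dominated convergence.
\end{proof}

\begin{rem}
For a smooth solution, each $u_i$ solves the scalar equation $u_t+(u^2/M)_x=0$,
with the same coefficient $M(t,x)$. The computation above shows that
$p(\lambda,s(t,x))$ is a further, complex, solution of this equation.
\end{rem}

Let $\mathcal V$ be the smallest complex vector space of pairs of bounded Borel
functions on $\Delta$ that contains the Lipschitz convex pairs and is closed under
pointwise limits of uniformly bounded sequences. For a height $0<h<\bar H$ and
$a\in\R$ we introduce the jumps
\begin{equation}\label{eq:chi}
\chi_{h,a}=p_h^-(a)-p_h^+(a),\qquad
\psi_{h,a}=\frac{p_h^-(a)^2-p_h^+(a)^2}{M}.
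\end{equation}
By (p-i)--(p-iv), both are strictly positive on $\{r_h>a,\ H\ge h\}$ and vanish
elsewhere. For a nonempty proper subset $S$ of $\{1,\dots,N\}$ we put
\[
C_S=\Big\{s\in\Delta:\ \min_{i\in S}u_i>\max_{i\notin S}u_i\Big\}.
\]

\begin{prop}\label{prop:V}
Let $0<h<\bar H$ be a height and let $a\in\R$.
\begin{itemize}
\item[(a)] The pairs $\big(p_h^\pm(a),\,p_h^\pm(a)^2/M\big)$ and
$(\chi_{h,a},\psi_{h,a})$ belong to $\mathcal V$.
\item[(b)] If $\pi\sum_{i\in S}\mu_i=h$, then
$\mathbf 1_{C_S}\,(\chi_{h,a},\psi_{h,a})$ belongs to $\mathcal V$.
\end{itemize}
\end{prop}

Part (b) is only needed when two different sets $S$ have the same height, for
instance when two viscosities are equal.

\begin{proof}
(a) Let $\lambda\in B\setminus L$. In \eqref{eq:increment} take
$\lambda'=\lambda+\rho$ and $\lambda'=\lambda+\ii\rho$, divide by $\rho$, and let
$\rho\downarrow0$. The quotients are uniformly bounded. They converge to the
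imaginary and to the real part of $(p,p^2/M)$, respectively. So this pair is in
$\mathcal V$, and it remains to let $\lambda\to a+\ii h$ from either side.

(b) Put $\lambda=a+\ii h$, and let $\rho>0$ be smaller than the distance between
any two heights. The average
\[
(\bar\eta,\bar q)=\frac1{2\pi}\int_0^{2\pi}
\big(\eta_{\lambda+\rho e^{\ii\phi}},\,q_{\lambda+\rho e^{\ii\phi}}\big)\,d\phi
\]
is a Lipschitz convex pair.

Let $s\in\Delta^\circ$ be a boundary point of $C_S$, so that
$\min_Su_i=\max_{S^c}u_i$. Each $S_j(s)$ is then a proper subset or a proper
superset of $S$, and $\Omega_s$ has no slit at height $h$. The closed disc of
centre $\lambda$ and radius $\rho$ thus lies in $\Omega_s$. By \eqref{eq:open} it
also lies in $\Omega_{s'}$ for all $s'$ near $s$. The mean value property of
$\im E$ and $\im J$ gives $(\bar\eta,\bar q)=(\eta_\lambda,q_\lambda)$ in a
neighbourhood of $s$.

Consider the pair equal to $(\bar\eta,\bar q)$ on $C_S$ and to
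$(\eta_\lambda,q_\lambda)$ on $\Delta\setminus C_S$. Near each point of
$\Delta^\circ$ it coincides with one of these two convex pairs. Convexity is a
local property and the gradients are bounded, so its restriction to
$\Delta^\circ$ extends to a Lipschitz convex pair. The extension is given by the
same formula. Indeed, for $s\in\Delta\setminus\Delta^\circ$, the open segment from
$s$ to $s^*$ lies in $\Delta^\circ$, and the $u_i$ have the same ordering on it as
at $s$. Subtracting $(\eta_\lambda,q_\lambda)$ we conclude that
\[
\mathbf 1_{C_S}\,\frac\pi\rho\,
\big(\eta_\lambda-\bar\eta,\ q_\lambda-\bar q\big)\in\mathcal V .
\]

Now let $\rho\downarrow0$. By \eqref{eq:increment}, the quotient
$(\eta_{\lambda+\rho e^{\ii\phi}}-\eta_\lambda)/\rho$ is uniformly bounded, and it
converges to $\im(e^{\ii\phi}p_h^\pm(a))$ when $\pm\sin\phi>0$. Therefore
\[
\frac\pi\rho(\eta_\lambda-\bar\eta)\longrightarrow
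\re\big(p_h^-(a)-p_h^+(a)\big)=\chi_{h,a}.
\]
In the same way $\pi(q_\lambda-\bar q)/\rho\to\psi_{h,a}$.
\end{proof}

\section{Young measures and compensated compactness}
\label{sec:young}

Let $\nu$ be a probability measure on $\Delta$, and denote by $\av{\cdot}$ the
integral with respect to $\nu$. Tartar's equation for two pairs $(\eta,q)$ and
$(\eta',q')$ is
\begin{equation}\label{eq:tartar}
\av{\eta q'-\eta'q}=\av\eta\av{q'}-\av{\eta'}\av q .
\end{equation}

\begin{theorem}\label{th:dirac}
If \eqref{eq:tartar} holds for all Lipschitz convex pairs, then $\nu$ is a Dirac
mass.
\end{theorem}

Equation \eqref{eq:tartar} is linear in each pair, and is preserved under bounded
pointwise limits of each pair. Extending it first in one argument and then in the
other, we see that it holds for all pairs in $\mathcal V$. The main step is to
show that the comb does not depend on the state.

\begin{lem}\label{lem:key}
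Under the assumption of Theorem \ref{th:dirac}, there is a comb $\Omega$ such that
$\Omega_s=\Omega$ for $\nu$-almost every $s$.
\end{lem}

\begin{proof}
Let $h^*$ be the largest height such that $\nu(H=h^*)>0$. We prove the following
claim for the heights $0<h<h^*$, by descending induction:
\begin{equation}\label{eq:claim}
r_h\text{ is $\nu$-a.e.\ equal to a constant in }[-\infty,+\infty)
\text{ on the set }\{H\ge h\}.
\end{equation}
Since $r_h=+\infty$ on $\{H=h\}$, the claim implies $\nu(H=h)=0$. Once it is known
for all $h$, we have $H=h^*$ almost everywhere, and all the slits are fixed. This
gives the lemma.

Fix $h$, and assume \eqref{eq:claim} for the heights in $(h,h^*)$, if there are
any. The function $r_h$ is Borel, because $\{r_h<a\}=\{\im p_h^+(a)>0\}$. Let
$\alpha\le\beta$ be its essential infimum and supremum on $\{H\ge h\}$. We have
$\alpha<+\infty$, since $r_h<+\infty$ on $\{H=h^*\}$. It is therefore enough to
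prove that $\alpha=\beta$. Assume that $\alpha<\beta$.

Define
\[
P(\lambda)=\av{p(\lambda,\cdot)},\qquad Q(\lambda)=\av{p(\lambda,\cdot)^2/M}.
\]
By \eqref{eq:pbound} and dominated convergence, these functions are holomorphic in
$B\setminus L$ and extend continuously to each side of the line $\im\lambda=h$. We
write $P^\pm(a)$ and $Q^\pm(a)$ for their boundary values at $a+\ii h$, and we omit
the index $h$ from $p_h^\pm$, $\chi_{h,a}$ and $\psi_{h,a}$.

\emph{Step 1: a common speed.} For $b<\beta$ the numbers $\av{\chi_b}$ and
$\av{\psi_b}$ are positive. Let $c(b)=\av{\psi_b}/\av{\chi_b}$. By Proposition
\ref{prop:V}(a) and \eqref{eq:tartar},
\begin{equation}\label{eq:keyrelation}
\av{\chi_b\,\frac{p^+(a)^2}{M}-\psi_b\,p^+(a)}
=\av{\chi_b}\big(Q^+(a)-c(b)P^+(a)\big).
\end{equation}
Let $\alpha<a\le b<\beta$. The integrand on the left vanishes unless $r_h>b$, and
in that case $p^+(a)$ is real. So the left-hand side is real, which means that
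\begin{equation}\label{eq:imaginary}
\im Q^+(a)=c(b)\,\im P^+(a).
\end{equation}
Now $\im p^+(a)\ge0$ for every state, with strict inequality on $\{r_h<a\}$. This
set has positive measure because $a>\alpha$. Thus $\im P^+(a)>0$, and
\eqref{eq:imaginary} shows that $c(b)$ does not depend on $b\in[a,\beta)$. Hence
$c(b)$ equals a constant $c>0$ on $(\alpha,\beta)$.

\emph{Step 2: analytic continuation.} Put $K=Q-cP$. Its jump across the line is
\[
K^-(a)-K^+(a)=\av{\psi_a}-c\av{\chi_a}.
\]
This vanishes for $\alpha<a<\beta$ by Step 1. It also vanishes for $a\ge\beta$,
where $\chi_a=\psi_a=0$ almost everywhere. By Morera's theorem, $K$ is holomorphic
across the half-line $(\alpha,+\infty)+\ii h$. In particular
$a\mapsto\im K(a+\ii h)$ is real-analytic on $(\alpha,+\infty)$. It vanishes on
$(\alpha,\beta)$ by \eqref{eq:imaginary}. Therefore
\begin{equation}\label{eq:real}
K(a+\ii h)\in\R\qquad\text{for all }a>\alpha .
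\end{equation}

\emph{Step 3: reflection.} Choose $R\in\R$ larger than $\alpha$ and than the
constants given by \eqref{eq:claim} for the heights in $(h,h^*)$. Consider the
half-strip
\[
\Pi=\{\re\lambda>R,\ h<\im\lambda<h^*\}.
\]
By the induction hypothesis, almost every state is of one of two kinds. Either
$H(s)=h^*$ and $\Pi\subset\Omega_s$, or $H(s)\le h$ and $p(\cdot,s)=0$ on $\Pi$.
So $K$ is holomorphic on $\Pi$. It is bounded there by \eqref{eq:pbound}, and it is
continuous up to the two horizontal sides. It is real on the lower side by
\eqref{eq:real}, and on the upper side by (p-iii) and (p-iv).

Repeated Schwarz reflection extends $K|_\Pi$ to a bounded holomorphic function on
$\{\re\lambda>R\}$ with period $2\ii(h^*-h)$. This is a bounded holomorphic
function of $e^{-\pi\lambda/(h^*-h)}$ in a punctured disc, and the singularity is
removable. So there is a constant $K_\infty$ such that, on the upper side of $\Pi$,
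\begin{equation}\label{eq:exponential}
K(a+\ii h^*)=K_\infty+O\big(e^{-\pi a/(h^*-h)}\big)\qquad\text{as }a\to+\infty .
\end{equation}
On the other hand, on the same side,
\[
K(a+\ii h^*)=\av{\mathbf 1_{\{H=h^*\}}\;p_{h^*}^-(a)
\Big(\frac{p_{h^*}^-(a)}{M}-c\Big)} .
\]
By \eqref{eq:wall} and dominated convergence,
\[
\lim_{a\to+\infty}a\,K(a+\ii h^*)=-c\,\nu(H=h^*).
\]
The limit is finite, so $K_\infty=0$. It is also nonzero, which contradicts
\eqref{eq:exponential}.
\end{proof}

\begin{lem}\label{lem:injective}
If $\Omega_s=\Omega_{s'}$, then $F_s=F_{s'}$.
\end{lem}

\begin{proof}
The map $T=\Phi_{s'}^{-1}\circ\Phi_s$ is a M\"obius automorphism of $\C_-$. By
\eqref{eq:Phi}, $|\im T(y)-\im y|\le\bar H$. Letting $\im y\to-\infty$ we find that
$T(y)=y+y_0$ with $y_0$ real. Hence $\Phi_s'(y)=\Phi_{s'}'(y+y_0)$, as rational
functions. By \eqref{eq:Phi} again, $0$ is the smallest real zero of both
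$\Phi_s'$ and $\Phi_{s'}'$. So $y_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:dirac}]
By Lemmas \ref{lem:key} and \ref{lem:injective}, $F_s$ equals a fixed function $F$
for almost every $s$. This function determines the values $v_j$, the heights $h_j$,
the number $M=-\Phi_s''(0)$, and all the boundary values $p_h^\pm(a)$. The state
$s$ is determined by the $v_j$ together with the sets $S_j(s)$. It remains to show
that each $S_j(s)$ is constant almost everywhere.

This is clear if $h_j=\bar H$. Otherwise put $h=h_j$, and let $S$ be a set with
$\pi\sum_{i\in S}\mu_i=h$. The superlevel sets of $i\mapsto u_i$ are nested, so each
is determined by its height. Hence, for almost every $s$, we have $S_j(s)=S$ if and
only if $s\in C_S$. Let $a,b<r_h$. We apply \eqref{eq:tartar} to the two pairs given
by Proposition \ref{prop:V}(b). Since $\chi_{h,a}$, $\psi_{h,a}$, $\chi_{h,b}$ and
$\psi_{h,b}$ are now positive constants, we obtain
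\begin{equation}\label{eq:zeroone}
\big(\nu(C_S)-\nu(C_S)^2\big)
\Big[(p_h^++p_h^-)(b)-(p_h^++p_h^-)(a)\Big]=0 .
\end{equation}

The function $p_h^++p_h^-$ is not constant on $(-\infty,r_h)$. For $j=k$ this
follows from (p-iii). For $j<k$, suppose that it equals a constant $\kappa$, which
is positive by (p-ii). Then $\re F(p)=\re F(\kappa-p)$ on an interval, so
$F'(p)=-F'(\kappa-p)$ as rational functions. This is impossible, because by
\eqref{eq:Fprime} the function $F'$ has exactly one double pole, at $p=0$.

Thus \eqref{eq:zeroone} gives $\nu(C_S)\in\{0,1\}$ for every such $S$, and $S_j(s)$
is constant almost everywhere.
\end{proof}

\section{Proof of Theorems \ref{th:main} and \ref{th:compact}}
\label{sec:proof}

We use the div-curl lemma \cite{Mu,Ta} in the following form. Let $(a_n,b_n)$ and
$(a_n',b_n')$ converge weakly-$*$ in $L^\infty(O)$ to $(a,b)$ and $(a',b')$. If
$\partial_ta_n+\partial_xb_n$ and $\partial_ta_n'+\partial_xb_n'$ are precompact in
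$H^{-1}_\loc(O)$, then $a_nb_n'-a_n'b_n$ converges weakly-$*$ to $ab'-a'b$.

\begin{proof}[Proof of Theorem \ref{th:compact}]
Along a subsequence, $s^n$ generates a Young measure \cite{Ta}. That is, there are
probability measures $\nu_{t,x}$ on $\Delta$ such that $w(s^n)$ converges
weakly-$*$ to $\int w\,d\nu_{t,x}$ for every $w\in C(\Delta)$.

Choose a countable family of Lipschitz convex pairs that is dense among them in the
uniform norm. By the div-curl lemma, for almost every $(t,x)$ the measure
$\nu_{t,x}$ satisfies \eqref{eq:tartar} for any two pairs of this family. By density
it does so for all Lipschitz convex pairs. Theorem \ref{th:dirac} gives
$\nu_{t,x}=\delta_{s(t,x)}$, where $s$ is the weak limit of $s^n$. Taking
$w=|\cdot|^2$, we see that $s^n\to s$ in $L^2_\loc(O)$. A further subsequence
converges almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
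By Corollary \ref{cor:murat} and Theorem \ref{th:compact}, a subsequence of $s^\eps$
converges almost everywhere to a function $s$ with values in $\Delta$. Dominated
convergence in \eqref{eq:ventropy} gives \eqref{eq:entropy}.

Let $\varphi\in C_c^\infty(\R^2)$, with $\varphi_x(t,0)=0$ if $I=(0,\infty)$. The
integral equation \eqref{eq:mild} implies
\[
\int_0^\infty\!\!\int_I\big(s^\eps(\varphi_t+\eps\varphi_{xx})
+f(s^\eps)\varphi_x\big)\,dx\,dt
+\int_Is_0\,\varphi(0,x)\,dx+\int_0^\infty g\,\varphi(t,0)\,dt=0 .
\]
In the limit we obtain \eqref{eq:weak} for these test functions. This completes the
proof if $I=\R$.

If $I=(0,\infty)$ and $\varphi$ is arbitrary, we apply \eqref{eq:weak} to
$\varphi(t,\zeta_\delta(x))$. Here $\zeta_\delta$ is smooth on $[0,\infty)$, vanishes
near $0$, and satisfies $0\le\zeta_\delta'\le1$, with $\zeta_\delta'=1$ for
$x\ge\delta$. As $\delta\to0$, these test functions and their first derivatives
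converge boundedly to those of $\varphi$ in $\{x>0\}$, and their value at $x=0$ is
$\varphi(t,0)$. So \eqref{eq:weak} holds for $\varphi$.
\end{proof}

\section{Compactness and decay of entropy solutions}
\label{sec:decay}

Theorem \ref{th:compact} makes no assumption on the data, so oscillations in the
saturations do not survive for any positive time. By the scaling argument of Chen and
Frid \cite{CF}, this also determines the large-time behaviour of periodic solutions.

\begin{cor}\label{cor:decay}
Every sequence of entropy solutions, with arbitrary data, has a subsequence that
converges almost everywhere. If $I=\R$ and $s$ is an entropy solution of period $1$ in
$x$, then, with $\bar s=\int_0^1s_0\,dx$,
\[
\operatorname*{ess\,lim}_{t\to\infty}\int_0^1|s(t,x)-\bar s|^2\,dx=0 .
\]
\end{cor}

\begin{proof}
For entropy solutions, the distributions $\eta(s)_t+q(s)_x$ are nonpositive and
uniformly bounded in $W^{-1,\infty}$. They are therefore locally bounded measures.
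Murat's lemma and Theorem \ref{th:compact} give the first statement.

In the periodic case, \eqref{eq:weak} gives $\int_0^1s(t,x)\,dx=\bar s$ for almost
every $t$. The entropy solutions $s(nt,nx)$ thus converge weakly to $\bar s$, and by
the first statement they converge in $L^1((0,1)^2)$. Put
\[
D(t)=\int_0^1\eta_*(s(t,x))\,dx-\eta_*(\bar s).
\]
It follows that $n^{-1}\int_0^nD(t)\,dt\to0$. By \eqref{eq:entropy}, $D$ is
nonincreasing outside a null set, so $D(t)\to0$ outside that set. Finally
$\eta_*-|s|^2/2$ is convex, and Jensen's inequality gives
$\int_0^1|s-\bar s|^2\,dx\le2D(t)$.
\end{proof}

For periodic initial data, the solutions of Theorem \ref{th:main} are periodic, by
uniqueness for \eqref{eq:mild}. The corollary therefore applies to them.

\end{document}
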